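\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assA}{Assumption A}
\newtheorem*{assB}{Assumption B}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\EE{\mathcal E}
\def\eps{\varepsilon}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\avg}{avg}

\title[Gradient diffusions with non-Gibbsian stationary laws]{Homogeneous gradient diffusions with non-Gibbsian stationary laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
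We study diffusions indexed by $\Z^d$ that are driven by independent Brownian motions and have as drift the negative gradient of a finite-range Hamiltonian. Classical theorems of Holley, Stroock and Fritz say that their stationary laws are Gibbs measures when $d\le2$, and also when both the Hamiltonian and the law are translation invariant. We show that translation invariance of the Hamiltonian alone is not enough. For every $d\ge7$ we construct a translation-invariant system with smooth Lipschitz drift and a stationary law that is not Gibbs, although its configurations grow no faster than independent Gaussian variables. We also show that Gibbs uniqueness does not imply ergodicity. For every $d\ge3$ there is a bounded, smooth, inhomogeneous finite-range interaction between Ornstein--Uhlenbeck processes that has exactly one Gibbs measure and more than one stationary law. In both examples a current of free energy arrives from infinity.
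\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Discussion of results}

Fix positive integers $d$ and $m$ and a finite-range Hamiltonian $H$ on $(\R^m)^{\Z^d}$. The associated gradient system is
\begin{equation}\label{SDE}
dX_v(t)=-\nabla_vH(X(t))\,dt+\sqrt2\,dW_v(t),\qquad v\in\Z^d,\quad t\ge0,
\end{equation}
where the $W_v$ are independent $m$-dimensional Brownian motions. This is the basic example of a system of locally interacting diffusions, and on bounded time intervals its Gibbsian structure is well understood. After earlier work in \cite{Deu,CRZ}, Lacker, Ramanan and Wu \cite{LRW} proved, on general graphs and without a gradient assumption, that the second-order Markov property passes from the initial states to the trajectories. They also put the Gibbs measures on path space in bijection with those for the initial law, so that Gibbs uniqueness propagates to every finite horizon.

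At infinite horizon there are two corresponding questions.
\begin{enumerate}
\item[(Q1)] Is every stationary law of \eqref{SDE} a Gibbs measure for $H$?
\item[(Q2)] If $H$ has a single Gibbs measure, is it the only stationary law?
\end{enumerate}
They underlie the study of the long-time behavior of the local equations of \cite{LRW2}. For instance, \cite{LZ,HR} relate stationary laws on regular trees to Gibbs measures within a class of homogeneous Markov fields. In (Q1) one must restrict the growth of configurations, since even the discrete heat equation has time-periodic solutions of exponential growth. We use the restrictive notion of temperedness of Lebowitz and Presutti \cite{LP}, namely $|X_v|=O(\sqrt{\log|v|})$. This is the growth of independent Gaussian variables.

The known positive answers to (Q1) descend from Holley's free energy method \cite{Hol}. Holley and Stroock treated spin flips \cite{HS77} and circle-valued diffusions \cite{HS81}, and Fritz \cite{Fri} treated unbounded spins. Under suitable growth and moment conditions, every stationary law is Gibbs if $d\le2$. In any dimension, a translation-invariant stationary law of a translation-invariant system is Gibbs. Bogachev, R\"ockner and Wang \cite{BRW} gave further sufficient conditions, and Jahnel and K\"oppl \cite{JK} extended the low-dimensional theorem for finite spin spaces to time-periodic laws. For $d\ge3$ these methods leave both questions open; see \cite[Chapter IV]{Lig} for background and \cite[Remark 10.16]{BDV} for a recent summary. The rotating states of \cite{MS,JKu} do not bear on them, because there the dynamics is itself irreversible.

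Our first result (Theorem \ref{th:hom}) answers (Q1) negatively for a \emph{translation-invariant} Hamiltonian, in every dimension $d\ge7$ and within the tempered class. Our second result (Theorem \ref{th:unique}) answers (Q2) negatively for an inhomogeneous Hamiltonian in every dimension $d\ge3$, which is the whole range not covered by the classical method.

Both rest on one construction in $\Z^3$. At distance $R$ from the origin we stack a fixed large number of low-temperature Ising-like sheets of side about $\log R$. Such a stack behaves like a rigid rotor. It can be turned at a cost that is a small power of $R$, whereas slipping against its neighbors is suppressed by a large power of $R$. We link the rotors into a transient network with reduction gears, apply a torque far away, and let the place where it acts tend to infinity. Two functional inequalities show that a fixed amount of power still reaches a fixed neighborhood of the origin. Long unbranched parts of the network transmit this power but erase boundary conditions in equilibrium, which gives Gibbs uniqueness. The current survives square-summable errors in the drift. This lets us store the design of the network in additional massless fields, and so pass to a translation-invariant Hamiltonian.

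Several tools are classical. The entropy balance in Section \ref{sec:current} is a form of Holley's argument, and the resistance bound there uses the method of random paths \cite[Chapter 2]{LyP}. The estimates for one sheet are versions of surface-order large deviations \cite{Sch} and of the canonical path bound \cite{JS,Mar}. The idea of protecting a symbol by repeating it along extra dimensions appears in \cite{GR}.

We do not settle every form of the problem. The Hamiltonian in Theorem \ref{th:hom} has massless components, and the second moments of its stationary law grow logarithmically in $|v|$. The Hamiltonian in Theorem \ref{th:unique} is confining and the moments are uniformly bounded, but it is not translation invariant. Our proofs say nothing about translation-invariant systems with compact or uniformly confined spins.

The results are stated in Section \ref{sec:main} and proved in Sections \ref{sec:constr}--\ref{sec:infinite}.

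\subsection{Notation and basic definitions}

For a lattice point $u$, let $|u|$ be its supremum norm and put $\Log u=\log(e+|u|)$. Configurations are denoted by $\xi$. A function is \emph{local} if it depends on finitely many sites. We write $\avg_{z\in\Lambda}$ for the arithmetic mean over a finite set $\Lambda$. A Hamiltonian is a formal sum $H=\sum_uU_u$ of local functions, and it is \emph{homogeneous} if each $U_u$ is the translate of $U_0$ by $u$.\begin{definition}
Let $\mu$ be a probability measure on $(\R^m)^{\Z^d}$. It is \emph{tempered} if $\sup_v|\xi_v|^2/\Log v<\infty$ almost surely. It is a \emph{stationary law} if it is the one-time marginal of a time-stationary weak solution of \eqref{SDE}. It is a \emph{Gibbs measure} if, for each finite $\Lambda$, the conditional law of $\xi_\Lambda$ given the other spins has Lebesgue density proportional to $\exp(-\sum U_u)$, the sum running over the terms that involve $\Lambda$.
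\end{definition}

Let $\partial_v$ be the derivative in the first component of $\xi_v$, and set
\[
L_vf=\partial_v^2f-\partial_vH\,\partial_vf .
\]
A \emph{test function} is a smooth local function $f$ of the first components, with bounded derivatives, such that $\partial_vf=0$ when the first component of $\xi_v$ lies outside $[-1,1]$. In our examples $L_vf$ is then bounded and continuous. Integrating by parts under the conditional law of $\xi_v$ gives
\begin{equation}\label{ibp}
\int L_vf\,d\nu=0\qquad\text{for every Gibbs measure $\nu$ and every site $v$.}
\end{equation}

\section{Main results}\label{sec:main}

\subsection{The homogeneous case}

\begin{assA}
Each $U_u$ is the translate by $u$ of a fixed nonnegative quadratic form, plus a smooth function $\Phi_u\ge0$. For some $r<\infty$, both depend only on $(\xi_v)_{|v-u|\le r}$, and $\sup_u\|\Phi_u\|_{C^l}<\infty$ for each $l\ge0$.
\end{assA}

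Under Assumption A the drift is uniformly Lipschitz and of finite range. Picard iteration in a weighted $\ell^2$ space then shows that \eqref{SDE} is well posed for initial conditions of polynomial growth.

\begin{theorem}\label{th:hom}
Let $d\ge7$ and $m=d-1$. There is a homogeneous Hamiltonian satisfying Assumption A that has tempered Gibbs measures, and for which \eqref{SDE} has a tempered stationary law $\mu$ that is not a Gibbs measure. Moreover, $\int|\xi_v|^2\,d\mu\le C\Log v$ for all $v$.
\end{theorem}

\subsection{The case of a unique Gibbs measure}

\begin{assB}
Assumption A holds with $m=1$ and $U_u=\frac12\xi_u^2+\Phi_u$.
\end{assB}

\begin{theorem}\label{th:unique}
Let $d\ge3$. There is a Hamiltonian satisfying Assumption B that has exactly one Gibbs measure $\nu$, and for which \eqref{SDE} has a stationary law $\mu\ne\nu$ with $\sup_v\int e^{\xi_v^2/4}\,d\mu<\infty$.
\end{theorem}

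Since $\nu$ is stationary as well, this system is not ergodic.

\subsection{A stable current}

Both theorems are deduced in Section \ref{sec:infinite} from the next statement. Its last part says that \eqref{ibp} can be violated at a fixed place, by a fixed amount, through a change of the drift arbitrarily far away.

\begin{proposition}\label{pr:main}
There is a Hamiltonian $H$ on $\R^{\Z^3}$ satisfying Assumption B with the following properties.
\begin{enumerate}[(i)]
\item It has exactly one Gibbs measure.
\item For some $M$ and every $j\ge0$, the functions $\Phi_u$ with $2^j\le\Log u<2^{j+1}$, each translated by $-u$, form a set of at most $M$ elements.
\item There are finite sets $V_N$, increasing to a set $V$ that contains all sites on which the $\Phi_u$ depend, and smooth vector fields $B^N$ on $\R^{V_N}$. The functions $B^N_v(\xi)+\xi_v$ are bounded uniformly in $v$ and $N$, and for each $v\in V$ we have $B_v^N=-\partial_vH$ for all large $N$.
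\item There are a finite set $K\subset V$, a test function $f$ and $\delta>0$ such that the following holds for all large $N$. Let $\mu$ be a probability measure on $\R^{V_N}$ with finite second moments, and let $\mathsf e$ be a vector field with $\|\mathsf e\|_{L^2(\mu)}\le\delta$. If
\begin{equation}\label{FP}
\int\big(\Delta\phi+(B^N+\mathsf e)\cdot\nabla\phi\big)\,d\mu=0\qquad\text{for all }\phi\in C_c^\infty(\R^{V_N}),
\end{equation}
then $\sum_{v\in K}\int L_vf\,d\mu\le-1$.
\end{enumerate}
\end{proposition}

\section{Construction of the interaction}\label{sec:constr}

\subsection{Sheets and parameters}

Let $s:\R\to[-1,1]$ be smooth and odd, with $s=1$ on $[1,\infty)$, and write $\sigma_z=s(\xi_z)$. A \emph{sheet} is a family of real spins indexed by an $n\times n$ square $\Lambda\subset\Z^2$. Its reference law is
\[
\gamma(d\xi)\propto\exp\Big(\beta\sum_{z\sim z'}\sigma_z\sigma_{z'}-\frac12\sum_z\xi_z^2\Big)\,d\xi,
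\]
where the first sum is over the nearest-neighbor edges of $\Lambda$. Given $\eps>0$, call the sheet \emph{disordered} if $|\avg_z\sigma_z|<1-\eps$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{le:sheet}
For each $\eps\in(0,1)$ one can choose $\beta\ge1$, $s$ and $C$ so that, for all $n$ and all $f\in W^{1,2}(\gamma)$,
\[
\gamma(\text{disordered})\le2e^{-\eps n/8},\qquad \Var_\gamma f\le Ce^{5\beta n}\int|\nabla f|^2\,d\gamma .
\]
\end{lemma}

Put $\kappa=4^{-9}/100$ and $c_0=\kappa^2/16$. For integers $j\ge j_0$, set
\[
D_j=2^{2^j},\qquad \ell_j=D_j^4,\qquad w_j=2^{j-j_0},\qquad T_j=\frac{49}{c_0}\log D_j,
\]
and let $k=4^{j_0}$ and $\zeta=e^{2\pi\mathrm i/k}$. Note that $D_{j+1}=D_j^2$.

In Sections \ref{sec:constr}--\ref{sec:gibbs}, the constants implied by $O(\cdot)$ are numerical. We first fix $\eps\le1/100$ so small that each of the finitely many terms $O(\eps T_j)$ below is at most $\frac18\log D_j$. We then take $\beta$ and $s$ from Lemma \ref{le:sheet}. Finally we take $j_0$ so large that
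\begin{equation}\label{params}
2\pi/k\le\eps,\qquad 4T_j/k\le\eps^2w_j,\qquad e^{17\beta w_j}\le D_j^{1/8}\qquad\text{for all }j\ge j_0 .
\end{equation}
This is possible because $T_j/(kw_j)$ and $w_j/\log D_j$ are numerical multiples of $k^{-1/2}$. Constants $c,C>0$ may depend on these choices. They do not depend on $j$, or on the cutoff $N$ introduced later.

\subsection{The network}

Let $\tau(t)$ count the integers in $[0,t)$ that lie outside $\bigcup_{j\ge j_0}[\ell_j,\ell_j+D_j)$. Then $t/2\le\tau(t)\le t$. For $\omega\in[0,1)^2$, let
\[
y_j(t,\omega)=w_j\lfloor\tau(t)\omega/w_j\rfloor\in w_j\Z^2,
\]
with integer parts taken coordinatewise. Thus $y_j(t+1,\omega)-y_j(t,\omega)\in\{0,w_j\}^2$. For integers $\ell_j\le t<\ell_{j+1}+D_j$, the \emph{joints} and the \emph{rotors} of level $j$ and height $t$ are, respectively, the values as $\omega$ varies of
\[
\alpha_j(t,\omega)=\big(j,t,y_j(t,\omega)\big),\qquad b_j(t,\omega)=\big(j,t,y_j(t,\omega),y_j(t+1,\omega)\big).
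\]
We omit the joints of the lowest height $\ell_{j_0}$. For $b=b_j(t,\omega)$, define incidence numbers by
\[
[\alpha_j(t,\omega):b]=-1,\qquad[\alpha_j(t+1,\omega):b]=[\alpha_{j+1}(t,\omega):b]=1,
\]
whenever these joints exist, and $[\alpha:b]=0$ for all other joints. The three joints are determined by $b$, and the last exists exactly when $t\ge\ell_{j+1}$. Write $\alpha\sim b$ if $[\alpha:b]\ne0$. A joint has at most $8$ neighbors, and there are at most $32D_j^{24}$ rotors of level $j$.

One may think of a rotor as moving a token one step up. In each of the last $D_j$ steps of level $j$ it also emits a token of level $j+1$, and these steps form the gear. Give a joint of level $j$ and height $t$ the value
\[
a_\alpha=D_j^{-2}\min\{D_j,\ \ell_{j+1}+D_j-t\}\le1/D_j .
\]
Each emitting step lowers the value of the moving token by $D_j^{-2}=1/D_{j+1}$, which is the value of the emitted token. Hence
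\begin{equation}\label{conserve}
\sum_\alpha[\alpha:b]\,a_\alpha=0\qquad\text{for every rotor $b$ of height greater than }\ell_{j_0}.
\end{equation}

\subsection{The Hamiltonian}

For $b=(j,t,y,y')$ and $\alpha=(j,t,y)$, define the lattice squares
\[
\Lambda_b=y+[-w_j,2w_j)^2,\qquad\Lambda_\alpha=y+[0,w_j)^2,
\]
and put $T_b=T_\alpha=T_j$. If $\alpha\sim b$, then $\Lambda_\alpha\subset\Lambda_b$, $|\Lambda_\alpha|\ge|\Lambda_b|/9$ and $T_\alpha\ge T_b$. Also $\sum_{\alpha\sim b}T_\alpha\le4T_b$.

Each rotor $b$ carries $k$ sheets on $\Lambda_b$, with spins $\xi_{b,i,z}$ for $i\in\Z/k\Z$ and $z\in\Lambda_b$. At most $72k$ spins share a position $z$ and a height $t$. We place them at distinct sites $(z,72kt+l)\in\Z^3$ with $0\le l<72k$, and let $V$ be the set of sites used. Define complex numbers of modulus at most one by
\[
m_b(z)=\frac1k\sum_i\zeta^i\sigma_{b,i,z},\qquad p_\alpha(z)=\prod_{[\alpha:b]=1}m_b(z)\prod_{[\alpha:b]=-1}\overline{m_b(z)} .
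\]
Let $M_b=\avg_{z\in\Lambda_b}m_b(z)$, and define $P_\alpha$ like $p_\alpha(z)$ with $M_b$ in place of $m_b(z)$. Consider the functions
\[
\varphi(m)=\big(\tfrac13-|m|\big)_+,\qquad\psi(p)=\big(\tfrac1{100}-|\im p|\big)_+^2,
\]
whose Lipschitz constants are $1$ and $1/50$. Let $\varphi_\eps,\psi_\eps$ be their convolutions with a smooth radial probability density supported in the disc of radius $\eps$. The Hamiltonian is
\begin{equation}\label{Ham}
\begin{split}
H={}&\frac12\sum_v\xi_v^2-\beta\sum_{b,i}\ \sum_{z\sim z'\text{ in }\Lambda_b}\sigma_{b,i,z}\sigma_{b,i,z'}\\
&+\sum_bT_b\avg_{z\in\Lambda_b}\varphi_\eps(m_b(z))+\sum_\alpha T_\alpha\avg_{z\in\Lambda_\alpha}\psi_\eps(p_\alpha(z)).
\end{split}
\end{equation}
We call the second line the \emph{coupling energy}. If only the spins of $b$ are changed, and each $m_b(z)$ moves by at most $\eta$, then
\begin{equation}\label{lip}
\text{the coupling energy changes by at most }2T_b\eta .
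\end{equation}

Write out the averages as sums over $z$, assign each non-quadratic term to one of its sites, and add a common constant to obtain $\Phi_u\ge0$. The range is bounded, and so is $T_j/w_j^2$. Thus Assumption B holds. A term is determined by its level, its type and the relative positions of boundedly many spins. A site $u$ of level $j$ satisfies $c2^j\le\Log u\le C2^j$. This proves Proposition \ref{pr:main}(ii).

\section{Functional inequalities for a single rotor}\label{sec:rotor}

In this section and the next, fix $N>j_0$ and delete all rotors and joints of level greater than $N$. Let $V_N$ be the set of remaining sites of $V$, and let $H_N$ be the corresponding finite sum \eqref{Ham}. Let $\nu$ be the probability measure on $\R^{V_N}$ with density proportional to $e^{-H_N}$. We write $\nabla_b$ for the gradient in the spins of $b$, and $\EE_b(f)=\int|\nabla_bf|^2d\nu$. Throughout, $f\in W^{1,2}(\nu)$ and $j$ denotes the level of $b$.

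\subsection{Moves}

A \emph{move} of $b$ either negates all spins of one of its sheets or exchanges two of its sheets. Moves preserve Lebesgue measure and the first line of \eqref{Ham}.

By \eqref{lip}, the conditional law under $\nu$ of one sheet of $b$, given all other spins, has density between $e^{-4T_j/k}$ and $e^{4T_j/k}$ relative to $\gamma$. For two sheets the bounds are $e^{\pm8T_j/k}$ relative to $\gamma\otimes\gamma$. Lemma \ref{le:sheet} with $n=3w_j$ and \eqref{params} show that, under the conditional law of one sheet,
\begin{equation}\label{cond}
\PP(\text{disordered})\le2e^{-\eps w_j/4},\quad\text{and the Poincar\'e constant is at most }Ce^{16\beta w_j}.
\end{equation}
A move $g$ acts on at most two sheets and preserves $\gamma\otimes\gamma$. Under that measure the integral of $|f\circ g-f|^2$ is therefore at most $4\Var f$. Tensorizing the Poincar\'e inequality and using the density bounds gives
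\begin{equation}\label{onemove}
\int|f\circ g-f|^2\,d\nu\le Ce^{16\beta w_j}\EE_b(f).
\end{equation}

Let $R_b$ be the cyclic shift of the sheets of $b$, given by $(R_b\xi)_{b,i,z}=\xi_{b,i-1,z}$. It multiplies $m_b(z)$ by $\zeta$, and it multiplies $p_\alpha(z)$ and $P_\alpha$ by $\zeta^{[\alpha:b]}$.

\begin{lemma}\label{le:path}
Let $g_1,\dots,g_n$ be moves of $b$, with $n\le k^2$, and put $G_l=g_l\circ\dots\circ g_1$. Suppose that $H_N\circ G_l-H_N\le h$ on an event $E$ for $0\le l\le n$. Then
\begin{equation}\label{path}
\int_E|f\circ G_n-f|^2\,d\nu\le Ce^{h+16\beta w_j}\EE_b(f).
\end{equation}
The shift $R_b$ is a composition of $k-1$ moves along which $H_N$ stays within $18T_j/k$ of its initial value, and
\begin{equation}\label{rot}
\int|f^2\circ R_b-f^2|\,d\nu\le CD_j^{1/8}\|f\|_{L^2(\nu)}\,\EE_b(f)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
A change of variables gives
\[
\int_E|f\circ G_l-f\circ G_{l-1}|^2d\nu\le e^h\int|f\circ g_l-f|^2d\nu,
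\]
so \eqref{path} follows from \eqref{onemove}. To obtain $R_b$, exchange position $0$ with positions $1,2,\dots,k-1$ in turn. At each stage all sheets but one are displaced by at most one position. Hence $m_b(z)$ has moved by at most $(2\pi+2)/k\le9/k$, and \eqref{lip} gives the energy bound. Since $18T_j/k\le w_j$, we obtain $\|f\circ R_b-f\|_2^2\le Ce^{17\beta w_j}\EE_b(f)$ and $\|f\circ R_b\|_2^2\le e^{w_j}\|f\|_2^2$. Now \eqref{rot} follows from Cauchy--Schwarz and \eqref{params}.
\end{proof}

\subsection{Unstable events}

We call an event $E$ \emph{unstable at $b$} if, for all $f$,
\begin{equation}\label{unstable}
\int_Ef^2\,d\nu\le CD_j^{-48}\int f^2\,d\nu+CD_j^{1/4}\EE_b(f).
\end{equation}
As always, $C$ is uniform in $b$ and $N$. A rotor is \emph{aligned} if fewer than $\eps k$ of its sheets are disordered.

\begin{lemma}\label{le:align}
The event that $b$ is not aligned is unstable at $b$.
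\end{lemma}

\begin{proof}
Fix a list of $\lceil\eps k\rceil$ sheets of $b$, and let $E_l$ be the event that the first $l$ of them are disordered. Under any probability measure,
\[
\E[f^21_E]\le2\PP(E)\E[f^2]+2\Var f.
\]
Apply this to the conditional law of the $l$th sheet, on which $E_{l-1}$ does not depend. By \eqref{cond},
\[
\int_{E_l}f^2\,d\nu\le4e^{-\eps w_j/4}\int_{E_{l-1}}f^2\,d\nu+Ce^{16\beta w_j}\EE_b(f).
\]
Iterate, use $e^{-\eps^2kw_j/4}\le e^{-T_j}\le D_j^{-48}$, and sum over the possible lists.
\end{proof}

Let $\bar\sigma_i=\avg_z\sigma_{b,i,z}$. Then $\avg_z|\sigma_{b,i,z}-\bar\sigma_i|\le2(1-|\bar\sigma_i|)$. For an aligned rotor this gives
\begin{equation}\label{aligned}
\frac1k\sum_i(1-|\bar\sigma_i|)\le2\eps,\qquad\avg_{z\in\Lambda_b}|m_b(z)-M_b|\le4\eps .
\end{equation}
Let $\mathcal A_b$ be the event that $b$ and all rotors sharing a joint with it are aligned. Moves preserve $\mathcal A_b$. On this event, \eqref{aligned} shows that the part of the coupling energy involving $b$ equals $\mathsf h_b+O(\eps T_j)$, where
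\[
\mathsf h_b=T_j\varphi(M_b)+\sum_{\alpha\sim b}T_\alpha\psi(P_\alpha).
\]

\begin{lemma}\label{le:descent}
For $\alpha\sim b$, the following events are unstable at $b$:
\[
E'=\mathcal A_b\cap\{|M_b|<1/4\},\qquad E''=\mathcal A_b\cap\{|P_\alpha|\ge4^{-8},\ |\im P_\alpha|\le2\eps\}.
\]
\end{lemma}

\begin{proof}
For each configuration in either event we shall find at most $k^2$ moves with two properties. Along them $H_N$ rises by at most $O(\eps T_j)$, and at the end it has fallen by at least $c_0T_j-O(\eps T_j)\ge48\log D_j$. This suffices. Indeed, split the event according to the sequence used, which gives at most $C$ pieces. On a piece $E$ with composite map $G$ we have $\int_Ef^2\circ G\,d\nu\le D_j^{-48}\int f^2d\nu$, and \eqref{unstable} follows from \eqref{path}.

\emph{The event $E'$.} Write $M_b=|M_b|\mathsf u$ with $|\mathsf u|=1$, and put $c_i=\re(\bar{\mathsf u}\zeta^i)$. Negate, one at a time, the sheets with $|c_i|\ge1/4$ and $c_i\bar\sigma_i<0$. Each move increases $\re(\bar{\mathsf u}M_b)$ by at least a quarter of the distance traveled by $M_b$, and by at most $2/k$. For $x\in[0,1]$ we have
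\[
x1_{\{x\ge1/4\}}-x1_{\{x<1/4\}}\ge\tfrac43x^2-\tfrac13,
\]
and $\frac1k\sum_ic_i^2=\frac12$. By \eqref{aligned}, performing all these moves would give $\re(\bar{\mathsf u}M_b)\ge\frac13-2\eps$. We may therefore stop when this quantity first enters $[\frac3{10},\frac13]$. At any stage at which it has increased by $x$, the change in $\mathsf h_b$ is at most
\[
-T_jx+4T_j\cdot\tfrac1{50}\cdot4x\le-T_jx/2.
\]
At the end $x\ge1/20$, as required.

\emph{The event $E''$.} Consider multiplying $M_b$ by $e^{\mathrm i\vartheta}$, where $|\vartheta|\le\kappa/8$. The function $\psi$ is the squared distance to the set $\{|\im p|\ge1/100\}$. If $|p|\le1$ and $p_*$ is a nearest point of that set, then
\[
\psi(e^{\pm\mathrm i\vartheta}p)\le|e^{\pm\mathrm i\vartheta}p-p_*|^2\le\psi(p)\pm x\vartheta+2\vartheta^2
\]
for some real $x$ not depending on $\vartheta$. Hence, for a suitable choice of the sign of $\vartheta$, the joints other than $\alpha$ raise $\mathsf h_b$ by at most $8T_j\vartheta^2$ in total. At $\alpha$ we have $|\im(e^{\pm\mathrm i\vartheta}P_\alpha)|\ge4^{-8}|\vartheta|/2-4\eps$, and so
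\[
\psi(e^{\pm\mathrm i\vartheta}P_\alpha)-\psi(P_\alpha)\le-2\kappa|\vartheta|+O(\eps).
\]
Thus $\mathsf h_b$ changes by at most $-\kappa T_j|\vartheta|+O(\eps T_j)$. Apply $R_b$ or $R_b^{-1}$, according to the chosen sign, until $|\vartheta|\ge\kappa/16$. By Lemma \ref{le:path}, the intermediate moves cost only a further $O(T_j/k)=O(\eps T_j)$.
\end{proof}

\section{Proof of the current estimate}\label{sec:current}

\subsection{The driven system}

Fix a smooth real function $\Xi$ on $\mathbb C$ that equals $\frac k{2\pi}\arg p$ when $|\im p|\ge\eps$, where $\arg p\in(-\pi,\pi)$. Put
\[
Q=Q_N=\sum_\alpha a_\alpha\Xi(P_\alpha).
\]
The \emph{boundary} rotors are those of level $N$ and height at least $\ell_{N+1}$. They are the ones that lost a joint in the truncation. Write $\nabla Q=F+Z$, where $F$ consists of the components belonging to boundary rotors and $Z$ of all the others. Define
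\[
B^N=-\nabla H_N+F .
\]
Then Proposition \ref{pr:main}(iii) holds.

Let $\mu=\rho\nu$ be any probability measure with $\sqrt\rho\in W^{1,2}(\nu)$, and set
\[
J=F-\nabla\log\rho,\qquad I_b=\int|J_b|^2\,d\mu,\qquad I=\sum_bI_b .
\]
For a boundary rotor, let $Q^b$ be the sum of the terms of $Q$ that involve $b$. For other rotors let $Q^b=0$. Since $|Q^b|\le C$, the function $f_b=\sqrt\rho\,e^{-Q^b/2}$ satisfies
\begin{equation}\label{fb}
c\rho\le f_b^2\le C\rho,\qquad\EE_b(f_b)\le CI_b .
\end{equation}

Let $\mathcal B_b$ be the event that $|\im P_\alpha|\le2\eps$ for some $\alpha\sim b$. A joint has at most $8$ neighbors, so $|P_\alpha|\ge4^{-8}$ unless one of them has $|M_{b'}|<1/4$. Therefore $\mathcal B_b$ is covered by boundedly many of the events in Lemmas \ref{le:align} and \ref{le:descent}. These belong to rotors within bounded distance of $b$ in the network, whose levels differ from that of $b$ by at most one. Applying \eqref{unstable} to the functions in \eqref{fb} and summing, we get
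\begin{equation}\label{bad}
\sum_{b\text{ of level }j}\mu(\mathcal B_b)\le C\big(D_j^{24}D_{j-1}^{-48}+D_{j+1}^{1/4}I\big)\le CD_j^{1/2}(1+I).
\end{equation}

\subsection{Leakage and resistance}

The next two lemmas do not use stationarity. For $j_0\le n<N$, write $Z=Z^{\le n}+Z^{>n}$ according to the level of the components.

\begin{lemma}\label{le:leak}
We have $\int|Z^{>n}|^2d\mu\le CD_n^{-1}(1+I)$.
\end{lemma}

\begin{proof}
Let $b$ be a non-boundary rotor of level $j>n$. Outside $\mathcal B_b$ we have $M_b\ne0$, and \eqref{conserve} gives
\[
\nabla_bQ=\frac k{2\pi}\sum_\alpha[\alpha:b]\,a_\alpha\,\nabla_b\arg M_b=0.
\]
Everywhere, $|\nabla_bQ|\le C/D_j$. Now use \eqref{bad} and sum over $j>n$.
\end{proof}

\begin{lemma}\label{le:resist}
There is $c_1>0$ such that $I\ge c_1$ for all large $N$ and all $\rho$.
\end{lemma}

\begin{proof}
Let $h_b=1/D_{N+1}$ for boundary rotors and $h_b=0$ for the others. If $b$ is a boundary rotor, then outside $\mathcal B_b$ the shift $R_b$ changes $\Xi(P_\alpha)$ by exactly $[\alpha:b]$, because $2\pi/k\le\eps$. The deleted joint of $b$ has value $h_b$, so \eqref{conserve} gives $Q^b-Q^b\circ R_b=h_b$ there. Also,
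\[
e^{Q^b}(f_b^2\circ R_b-f_b^2)=e^{Q^b-Q^b\circ R_b}\rho\circ R_b-\rho.
\]
Multiply this by the bounded function $e^{h_b-Q^b+Q^b\circ R_b}$, which equals one outside $\mathcal B_b$. With \eqref{rot} and \eqref{fb} we obtain, for every rotor,
\begin{equation}\label{Delta}
\Delta_b:=\int|e^{h_b}\rho\circ R_b-\rho|\,d\nu\le CD_j^{1/8}I_b^{1/2}+C1_{\{b\text{ boundary}\}}\,\mu(\mathcal B_b).
\end{equation}

Fix $\omega\in[0,1)^2$. For $\ell_j\le t\le\ell_{j+1}$, define a word $\mathsf w_j(t)$ in the rotors by downward induction on $j\le N$. List $b_j(t',\omega)$ for $t\le t'<\ell_{j+1}+D_j$ in increasing order. If $j<N$, insert $\mathsf w_{j+1}(t')$ just after each letter with $t'\ge\ell_{j+1}$. In other words, each emitted token is carried out of the network before its parent moves again.

Write $\mathsf w_{j_0}(\ell_{j_0})=b^1\cdots b^L$ and $G_l=R_{b^l}\circ\dots\circ R_{b^1}$. This word contains $D_j/D_{j_0}$ subwords of level $j$, and $D_{N+1}/D_{j_0}$ boundary letters. Hence $\sum_lh_{b^l}=h:=1/D_{j_0}$.

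The whole word leaves every $p_\alpha(z)$ unchanged, and $\varphi_\eps$ is radial, so $G_L$ preserves $\nu$. If $b^l$ has level $j$, then $G_{l-1}$ multiplies $p_\alpha(z)$ by $\zeta$ for at most one joint of each level up to $j$, and leaves all other joints unchanged. Thus
\[
|H_N\circ G_{l-1}-H_N|\le\sum_{i\le j}T_i/k\le w_j\le\tfrac18\log D_j .
\]
Integrate the telescoping identity
\[
e^h\rho\circ G_L-\rho=\sum_{l=1}^Le^{h_{b^1}+\dots+h_{b^{l-1}}}\big(e^{h_{b^l}}\rho\circ R_{b^l}-\rho\big)\circ G_{l-1}
\]
against $\nu$, and then average over a uniform $\omega$. If $q_b$ is the mean number of occurrences of $b$ in the word, this gives
\begin{equation}\label{tele}
e^h-1\le C\sum_jD_j^{1/8}\sum_{b\text{ of level }j}q_b\Delta_b .
\end{equation}

At a given level $j$ and height $t$, the probabilities $\PP(b_j(t,\omega)=b)$ sum to one, and each is at most $(w_j/\tau(t))^2\le4w_j^2/t^2$. A letter of level $j$ occurs at most $D_j$ times. Therefore
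\[
\sum_{b\text{ of level }j}q_b^2\le D_j^2\sum_{t\ge\ell_j}\frac{4w_j^2}{t^2}\le\frac{8w_j^2}{D_j^2}\le8D_j^{-7/4}.
\]
This is where three dimensions are needed. Insert \eqref{Delta} into \eqref{tele}. Bound the first term by Cauchy--Schwarz, and the second by \eqref{bad} and $q_b\le3D_N^{-7/8}$. The result is
\[
h\le CI^{1/2}+CD_N^{-1/4}(1+I),
\]
which proves the lemma.
\end{proof}

\subsection{The entropy balance}

We use the following theorem of Bogachev and R\"ockner \cite{BR}; see also \cite[Section 3.1]{BKRS}. Let $\mu$ be a probability measure on a Euclidean space, and let $B\in L^2(\mu)$ be a vector field with $\int(\Delta\phi+B\cdot\nabla\phi)\,d\mu=0$ for all $\phi\in C_c^\infty$. Then $\mu$ has a Lebesgue density $\varrho$ with $\sqrt\varrho\in W^{1,2}$. Moreover, $\nabla\varrho/\varrho$ is the orthogonal projection of $B$ onto the closure $\mathcal G$ of $\{\nabla\phi:\phi\in C_c^\infty\}$ in $L^2(\mu)$.

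\begin{proof}[Proof of Proposition \ref{pr:main}(iv)]
Let $\mu$ satisfy \eqref{FP}, and take inner products and norms in $L^2(\mu)$. Since $\mu$ has finite second moments, truncation shows that $\nabla H_N$ and $\nabla Q$ lie in $\mathcal G$. By the theorem just quoted, $\mu=\rho\nu$ with $\nabla\log\rho\in\mathcal G$, and $J+\mathsf e$ is orthogonal to $\mathcal G$. Since $J+Z=\nabla Q-\nabla\log\rho$ belongs to $\mathcal G$, we have $\langle J+\mathsf e,J+Z\rangle=0$. That is,
\[
\langle J,Z^{\le n}\rangle=-I-\langle J,Z^{>n}\rangle-\langle\mathsf e,J+Z\rangle .
\]
By Lemmas \ref{le:leak} and \ref{le:resist}, we can fix $n$ so that $\|Z^{>n}\|\le\frac14I^{1/2}$ for all large $N$. The norm $\|Z^{\le n}\|$ is bounded independently of $N$, and $I\ge c_1$. So we can fix $\delta$ such that $|\langle\mathsf e,J+Z\rangle|\le I/4$. It follows that $\langle J,Z^{\le n}\rangle\le-c_1/2$.

For $v\in V_n$ we have $F_v=0$ and $\partial_vQ_N=\partial_vQ_{n+1}$. Integration by parts gives
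\[
\langle J,Z^{\le n}\rangle=-\sum_{v\in V_n}\int\partial_v\rho\,\partial_vQ_{n+1}\,d\nu=\sum_{v\in V_n}\int L_vQ_{n+1}\,d\mu .
\]
Take $K=V_n$ and $f=2Q_{n+1}/c_1$.
\end{proof}

\section{Proof of Gibbs uniqueness}\label{sec:gibbs}

We now prove Proposition \ref{pr:main}(i). A Gibbs measure exists because the interaction is bounded and of finite range \cite[Chapter 4]{Geo}. Spins outside $V$ are independent Gaussians under any Gibbs measure, and we ignore them.

Let $j$ be large, and put $t_0=\ell_j+D_{j-1}$ and $t_1=\ell_j+D_j-1$. Between these heights $\tau$ is constant and there is no gear. The rotors there form at most $32D_j^{24}$ disjoint chains, each with $n=t_1-t_0\ge D_j/2$ links. These chains separate the lower part of the network from the upper part.

Let $\gamma'$ be the law of a single rotor whose density relative to $\gamma^{\otimes k}$ is proportional to $\exp(-T_j\avg_z\varphi_\eps(m(z)))$. Two consecutive rotors of a chain, in states $\xi$ and $\xi'$, interact through the symmetric kernel
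\[
\mathsf K(\xi,\xi')=\exp\Big(-T_j\avg_{z\in\Lambda_\alpha}\psi_\eps\big(m(z)\overline{m'(z)}\big)\Big)\in[e^{-T_j/10^4},1].
\]
Let $\mathsf K^l$ denote its powers with respect to $\gamma'$, and put $\phi(\xi)=\int\mathsf K(\xi,\xi')\gamma'(d\xi')$.

\begin{lemma}\label{le:doeblin}
For large $j$ and all $\xi,\xi'$,
\[
cD_j^{-1/4}\phi(\xi)\phi(\xi')\le\mathsf K^4(\xi,\xi')\le\phi(\xi)\phi(\xi').
\]
\end{lemma}

\begin{proof}
The upper bound holds because $\mathsf K^2\le1$. Let $S$ and $S'$ be the sets of aligned states with $|M|\ge1/4$ and $|M|\ge1/3$, respectively. With $\gamma^{\otimes k}$-probability at least $2^{-k-1}$, no sheet is disordered and $\bar\sigma_i\re\zeta^i\ge0$ for all $i$. In that case $\re M\ge(1-\eps)/2$, so the state lies in $S'$.

By \eqref{aligned}, the weight defining $\gamma'$ is at least $e^{-O(\eps T_j)}$ on $S'$. It is at most $e^{-T_j/12+O(\eps T_j)}$ on aligned states outside $S$, and it never exceeds one. States that are not aligned have $\gamma^{\otimes k}$-measure at most $Ce^{-T_j}$, by Lemma \ref{le:sheet} and \eqref{params}. Hence, for large $j$,
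\[
\gamma'(S')\ge cD_j^{-1/8},\qquad\gamma'(S^c)\le CD_j^{1/4}e^{-T_j/12}\le\tfrac12\inf\mathsf K .
\]
In particular, $\int_S\mathsf K(\xi,\xi')\gamma'(d\xi')\ge\phi(\xi)/2$ for every $\xi$.

Now take two states in $S$ and a state in $S'$. For one of the $k$ cyclic shifts of the latter, the argument of $M$ is at distance at least $\pi/6$, modulo $\pi$, from those of the other two. If this shift is placed between them, both joints have $|\im P_\alpha|\ge1/24$, and so $\psi(P_\alpha)=0$. Since $\gamma'$ is invariant under cyclic shifts, on $S\times S$ we have
\[
\mathsf K^2\ge k^{-1}\gamma'(S')e^{-O(\eps T_j)}\ge cD_j^{-1/4}.
\]
Composing with $\mathsf K$ on both sides gives the lower bound.
\end{proof}

For positive bounded functions $F_1,F_2$, the ratio $\mathsf K^lF_1(\xi)/\mathsf K^lF_2(\xi)$ is the mean of $F_1/F_2$ under a probability measure that depends on $\xi$. For $l=4$, Lemma \ref{le:doeblin} shows that all these measures dominate $cD_j^{-1/4}$ times the normalization of $\phi F_2\gamma'$. Every four steps thus contract the oscillation of the ratio by a factor $1-cD_j^{-1/4}$. Starting from $F_1=\mathsf K(\cdot,\xi')$ and $F_2=\mathsf K(\cdot,\xi'')$, we find for large $j$ that
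\[
\frac{\sup_\xi\mathsf K^n(\xi,\xi')/\mathsf K^n(\xi,\xi'')}{\inf_\xi\mathsf K^n(\xi,\xi')/\mathsf K^n(\xi,\xi'')}\le1+e^{2T_j}\big(1-cD_j^{-1/4}\big)^{\lfloor(n-1)/4\rfloor}\le1+e^{-\sqrt{D_j}}.
\]

Condition a Gibbs measure on the rotors of height at least $t_1$, and integrate out the interiors of the chains. The resulting density of the rotors of height at most $t_0$ depends on the conditioning only through one factor $\mathsf K^n$ per chain and the normalization. For any two boundary conditions, the ratio of these densities is therefore at most $(1+e^{-\sqrt{D_j}})^{32D_j^{24}}$. This tends to one as $j\to\infty$, so any two Gibbs measures agree on local events. The proof of Proposition \ref{pr:main} is complete. \qed

\section{Stationary solutions on the infinite lattice}\label{sec:infinite}

We use two standard facts. First, consider a finite-dimensional equation
\[
dX=(-\mathsf AX+\mathsf f(X))\,dt+\sqrt2\,dW,
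\]
with $\mathsf A$ symmetric and positive definite and with $\mathsf f$ bounded and smooth. By the Krylov--Bogoliubov argument it has a stationary solution defined for all real times, and
\begin{equation}\label{duhamel}
X(t)=Y(t)+\int_0^\infty e^{-t'\mathsf A}\,\mathsf f(X(t-t'))\,dt',
\end{equation}
where $Y(t)$ is centered Gaussian with covariance $\mathsf A^{-1}$.

Second, let $X^N$ be stationary processes whose second moments at each site are bounded in $N$. Suppose that each fixed equation of \eqref{SDE} holds for $X^N$ when $N$ is large. Then the $X^N$, together with their Brownian motions, are tight in the product of the path spaces. Since each drift is continuous and local, every limit point is a stationary weak solution of \eqref{SDE}.

\subsection{Proof of Theorem \ref{th:unique}}

Take $H$ from Proposition \ref{pr:main}, and for $d>3$ put $\Phi_u=0$ off a copy of $\Z^3$. On $V_N$, let $X^N$ be the stationary diffusion with drift $B^N$. At all other sites use independent stationary Ornstein--Uhlenbeck processes. By \eqref{duhamel}, each $X_v^N(0)$ is within a fixed distance of a standard Gaussian variable. A limit point thus gives a stationary law $\mu$ with the stated tails. By Proposition \ref{pr:main}(iv) with $\mathsf e=0$, it satisfies $\sum_{v\in K}\int L_vf\,d\mu\le-1$. By \eqref{ibp} it is not the Gibbs measure. \qed

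\subsection{Proof of Theorem \ref{th:hom}}

Let $H$, $\Phi_x$, $r$, $M$, $B^N$, $K$, $f$ and $\delta$ be as in Proposition \ref{pr:main}. Put $n=d-3\ge4$. Write sites as $u=(x,y)\in\Z^3\times\Z^n$, and let $e_1,\dots,e_n$ be the unit vectors of the second factor. The spin at $u$ is $(\theta_u,g_u^0,g_u^1,\dots,g_u^n)$. The component $g^0$ will select a local interaction for $\theta$. The \emph{gates} $g^1,\dots,g^n$ will switch it on along $\{y=0\}$.

Let $A\ge1$ be a large parameter and put $\lambda(u)=A\sqrt{\Log u}$. Lay out closed intervals $\mathcal I_{j,l}\subset[0,\infty)$ of length $4A2^{j/2}$, for $j\ge0$ and $1\le l\le M$. Place them in lexicographic order, starting at $0$ and separated by unit gaps. By Proposition \ref{pr:main}(ii), we can attach functions of $(\theta_z)_{|z|\le r}$ to these intervals so that, whenever $2^j\le\Log x<2^{j+1}$, the translate of $\Phi_x$ by $-x$ is attached to some $\mathcal I_{j,l}$. Attach zero to any unused interval. Let $\bar g^0(x)$ be the midpoint of the interval used for $x$. That interval contains all points within $\lambda(x)$ of $\bar g^0(x)$, and $\bar g^0(x)\le C\lambda(x)$.

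Let $\Psi(g,\cdot)$ be the attached function when $g$ lies in one of the intervals. Extend it by smooth convex interpolation across the gaps, and constantly for $g<0$. Then $\Psi\ge0$, and $\Psi$ and each of its derivatives are bounded independently of $A$. Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Define $\widetilde H=\sum_uU_u$ by
\begin{equation}\label{homH}
U_u=\frac12\theta_u^2+\frac12\sum_{i=0}^n\ \sum_{\substack{1\le l\le n\\ l\ne i}}(g^i_{u+e_l}-g_u^i)^2+\Psi\big(g_u^0,(\theta_{(x+z,y)})_{|z|\le r}\big)\prod_{i=1}^n\chi(g^i_u).
\end{equation}
This Hamiltonian is homogeneous and satisfies Assumption A.

The quadratic part couples each $g^i$ along \emph{fibers}, which are lattices of dimension at least three contained in the sets $\{x\}\times\Z^n$. Define a profile by $\bar\theta_u=0$, $\bar g^0_u=\bar g^0(x)$ and, for $i\ge1$,
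\[
\bar g^i_u=\begin{cases}\lambda(x),&y_i=0,\\-\lambda\big((x,y_i)\big),&y_i\ne0.\end{cases}
\]
Each $\bar g^i$ is constant on its fibers, so the linear part of the drift vanishes at this profile.

Choose boxes that increase to $\Z^d$ and contain $V_N\times\{0\}$. Freeze the spins outside the $N$th box at the profile. Inside it, run \eqref{SDE} for $\widetilde H$ with one change: for $x\in V_N$, add $(B^N_x+\partial_xH)(\theta_{(\cdot,0)})$ to the drift of $\theta_{(x,0)}$. This term is uniformly bounded, and for fixed $x$ it vanishes when $N$ is large. Let $X^N$ be a stationary solution. Call a site $u$ \emph{faulty} if some component of $X^N_u(0)$ differs from the profile by more than $\lambda(u)-1$.

\medskip
\noindent\emph{Claim 1.} For large $A$, the deviations of $X^N(0)$ from the profile have uniformly bounded second moments. Moreover, $\PP(u\text{ is faulty})\le\eta_u$, where $\eta_u$ does not depend on $N$ and $\sum_u\eta_u\to0$ as $A\to\infty$.

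\begin{proof}[Proof of Claim 1]
Constants in this proof do not depend on $A$. Apply \eqref{duhamel} to the deviation from the profile. On the $\theta$ components, $\mathsf A$ is the identity and the integral term is bounded. On the $g^i$ components, $-\mathsf A$ is the Dirichlet Laplacian of the fibers. Its semigroup is nonnegative. Since the fibers have dimension at least three, its Green function is at most $C/(1+|u-u'|)$ within a fiber, and it is zero between fibers. In particular, all components of $Y$ have bounded variance.

The nonlinear force on a gate is nonpositive, because $\Psi\ge0$ and $\chi'\ge0$. Hence $g_u^i\le\bar g^i_u+Y^i_u$ for $i\ge1$, however the other components behave. The nonlinear forces on $g^0_u,\dots,g_u^n$ are bounded, and they all vanish outside the event $E_u$ that every gate at $u$ is positive. If $y\ne0$, choose $i$ with $|y_i|=|y|$. Then $\bar g^i_u=-\lambda(u)$, and therefore
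\[
\PP(E_u)\le\PP\big(Y^i_u>\lambda(u)\big)\le(e+|u|)^{-cA^2}.
\]

A fiber contains at most one site with $y=0$, and that site contributes at most $C$ to the integral in \eqref{duhamel}. Let $\mathsf R^i_u$ be the contribution of the other sites to the component $g_u^i$, and let $p=d+1$. By Minkowski's inequality and stationarity,
\[
\|\mathsf R^i_u\|_{L^p}\le C\sum_{u'}\frac{(e+|u'|)^{-cA^2/p}}{1+|u-u'|}\le\frac{C}{1+|u|}\sum_{u'}(e+|u'|)^{1-cA^2/p}.
\]
The last sum tends to zero as $A\to\infty$. This gives the moment bound. For large $A$, a fault at $u$ requires that some component of $Y_u$ exceed $\lambda(u)/2$ in modulus, or that some $|\mathsf R_u^i|$ exceed one. Gaussian tails and Markov's inequality now give the claim, because $(1+|u|)^{-p}$ is summable.
\end{proof}

Let $\widetilde L_v$ be the operator $L_v$ formed from $\widetilde H$, and regard $f$ as a function of $\theta_{(\cdot,0)}$.

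\medskip
\noindent\emph{Claim 2.} If $A$ is large, then $\sum_{x\in K}\E\,\widetilde L_{(x,0)}f(X^N(0))\le-1/2$ for all large $N$.

\begin{proof}[Proof of Claim 2]
For $x\in V_N$, the drift of $\theta_{(x,0)}$ is $B^N_x+\tilde{\mathsf e}_x$, where
\[
\tilde{\mathsf e}_x=\partial_xH(\theta_{(\cdot,0)})-\partial_{(x,0)}\widetilde H .
\]
If $(x',0)$ is not faulty, then the last term of \eqref{homH} at that site equals $\Phi_{x'}(\theta_{(\cdot,0)})$ as a function of $\theta$. Thus $\tilde{\mathsf e}_x$ is bounded, and it vanishes unless some $(x',0)$ with $|x'-x|\le r$ is faulty. By Claim 1, $\sum_x\E\,\tilde{\mathsf e}_x^2\le C\sum_u\eta_u$, which is at most $\delta^2$ for large $A$.

By It\^o's formula and stationarity, the law of $(\theta_{(x,0)})_{x\in V_N}$ satisfies \eqref{FP}, with $\mathsf e$ the conditional expectation of $\tilde{\mathsf e}$ given these variables. Proposition \ref{pr:main}(iv) gives $\sum_{x\in K}\E L_xf\le-1$. Finally $\widetilde L_{(x,0)}f=L_xf+\tilde{\mathsf e}_x\partial_xf$, and the error terms contribute at most $1/2$ when $A$ is large.
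\end{proof}

Fix such an $A$, and let $\mu$ be the one-time law of a limit point of $(X^N)$. It is a stationary law for $\widetilde H$. By Claim 2 and \eqref{ibp}, it is not a Gibbs measure. The bounds of Claim 1 pass to the limit, since being faulty is an open condition. The profile is $O(\sqrt{\Log u})$, so the moment bound follows, and the Borel--Cantelli lemma shows that $\mu$ is tempered.

It remains to exhibit a tempered Gibbs measure. Take independent standard Gaussians for $\theta$ and independent Gaussian free fields on the fibers. Give $g^0$ mean zero, and give each gate $g^i$ mean $-\lambda((x,y_i))$. This is a tempered Gibbs measure for the quadratic part of \eqref{homH}. By the Borel--Cantelli lemma, almost surely only finitely many of the events $E_u$ occur. The sum $\Sigma$ of the non-quadratic terms is then nonnegative and finite. Reweighting by $e^{-\Sigma}$ and normalizing gives a tempered Gibbs measure for $\widetilde H$. \qed

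\appendix

\section{Proof of the estimates for one sheet}\label{app}

\begin{proof}[Proof of Lemma \ref{le:sheet}]
Under $\gamma$, the conditional law of one spin given the others has density between $e^{-8\beta}$ and $e^{8\beta}$ relative to the standard Gaussian law. Call $z$ \emph{soft} if $|\sigma_z|<1$. Given $\beta$ and $\eta>0$, we can choose $s$ so that any $l$ given sites are all soft with probability at most $\eta^l$.

Let $\Gamma$ be a cut, that is, the edge boundary within $\Lambda$ of a set of sites. Negating the spins of that set shows that the signs disagree across every edge of $\Gamma$ with probability at most
\[
\E\exp\Big(-2\beta\sum_{zz'\in\Gamma}|\sigma_z\sigma_{z'}|\Big).
\]
The cut contains at least $|\Gamma|/4$ vertex-disjoint edges. So this expectation is at most $q^{|\Gamma|}$, where $q=(e^{-2\beta}+2\eta)^{1/4}$ is as small as we like.

A minimal cut is a simple cycle of the planar dual, so there are at most $2n^23^l$ minimal cuts with $l$ edges. The smaller side of such a cut has at most $\min(l^2,ln)$ sites. This is clear for $l\ge n$. For $l<n$, the uncut rows and columns all lie on one side, and the other side lies in the intersection of the cut rows with the cut columns.

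The edges across which the signs disagree form a disjoint union of minimal cuts. Let $S$ be the sum of the sizes of their smaller sides. Off those sides the sign is constant. Write $e^{S/n}$ as a product, over these cuts, of factors $1+(e^x-1)$, and expand. Using $e^x-1\le xe^x$ and the fact that a disjoint union of cuts is a cut, we get
\[
\E e^{S/n}\le\exp\Big(\sum_{l\ge1}2n^23^l\,\frac{l^2}n\,e^lq^l\Big)\le e^{\eps n/8}
\]
for small $q$. Hence $\PP(S\ge\eps n^2/4)\le e^{-\eps n/8}$. The probability of at least $\eps n^2/2$ soft sites is at most $2^{n^2}\eta^{\eps n^2/2}\le e^{-n}$ for small $\eta$. Outside these two events, $|\avg_z\sigma_z|\ge1-\eps$. This proves the first estimate.

For the second, let $\xi$ and $\xi'$ be independent with law $\gamma$. Turn $\xi$ into $\xi'$ one site at a time, in lexicographic order. At most $n+1$ edges leave an initial segment of this order. Exchanging $\xi$ and $\xi'$ on such a segment therefore gives a pair whose law has density at most $e^{4\beta(n+1)}$ relative to $\gamma\otimes\gamma$. By the one-site density bounds and the Gaussian Poincar\'e inequality, the step at site $z$ changes $f$ in mean square by at most $Ce^{4\beta n}\int|\partial_zf|^2d\gamma$. Cauchy--Schwarz over the $n^2$ steps gives
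\[
\Var_\gamma f\le Cn^2e^{4\beta n}\int|\nabla f|^2d\gamma,
\]
which implies the stated bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDV} D. A. Bignamini, F. C. De Vecchi and C. Villanueva Mariz, \emph{Integration by parts and DLR equations for SPDEs on the whole line}, arXiv:2611.14199.

\bibitem{BKRS} V. I. Bogachev, N. V. Krylov, M. R\"ockner and S. V. Shaposhnikov, \emph{Fokker--Planck--Kolmogorov equations}, Amer. Math. Soc., 2015.

\bibitem{BR} V. I. Bogachev and M. R\"ockner, \emph{Regularity of invariant measures on finite and infinite dimensional spaces and applications}, J. Funct. Anal. 133 (1995), 168--223.

\bibitem{BRW} V. I. Bogachev, M. R\"ockner and F.-Y. Wang, \emph{Invariance implies Gibbsian: some new results}, Comm. Math. Phys. 248 (2004), 335--355.

\bibitem{CRZ} P. Cattiaux, S. Roelly and H. Zessin, \emph{Une approche gibbsienne des diffusions browniennes infini-dimensionnelles}, Probab. Theory Related Fields 104 (1996), 147--179.

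\bibitem{Deu} J.-D. Deuschel, \emph{Infinite-dimensional diffusion processes as Gibbs measures on $C[0,1]^{\Z^d}$}, Probab. Theory Related Fields 76 (1987), 325--340.

\bibitem{Fri} J. Fritz, \emph{Stationary measures of stochastic gradient systems, infinite lattice models}, Z. Wahrsch. Verw. Gebiete 59 (1982), 479--490.

\bibitem{GR} P. G\'acs and J. Reif, \emph{A simple three-dimensional real-time reliable cellular array}, J. Comput. System Sci. 36 (1988), 125--147.

\bibitem{Geo} H.-O. Georgii, \emph{Gibbs measures and phase transitions}, 2nd ed., de Gruyter, 2011.

\bibitem{Hol} R. Holley, \emph{Free energy in a Markovian model of a lattice spin system}, Comm. Math. Phys. 23 (1971), 87--99.

\bibitem{HS77} R. Holley and D. Stroock, \emph{In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state}, Comm. Math. Phys. 55 (1977), 37--45.

\bibitem{HS81} R. Holley and D. Stroock, \emph{Diffusions on an infinite dimensional torus}, J. Funct. Anal. 42 (1981), 29--63.

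\bibitem{HR} K. Hu and K. Ramanan, \emph{An H-theorem for a conditional McKean--Vlasov process related to interacting diffusions on regular trees}, arXiv:2412.07710.

\bibitem{JK} B. Jahnel and J. K\"oppl, \emph{On the long-time behaviour of reversible interacting particle systems in one and two dimensions}, Probab. Math. Phys. 6 (2025), 479--503.

\bibitem{JKu} B. Jahnel and C. K\"ulske, \emph{A class of nonergodic interacting particle systems with unique invariant measure}, Ann. Appl. Probab. 24 (2014), 2595--2643.

\bibitem{JS} M. Jerrum and A. Sinclair, \emph{Approximating the permanent}, SIAM J. Comput. 18 (1989), 1149--1178.

\bibitem{LRW} D. Lacker, K. Ramanan and R. Wu, \emph{Locally interacting diffusions as space-time Markov random fields}, arXiv:1911.01300.

\bibitem{LRW2} D. Lacker, K. Ramanan and R. Wu, \emph{Marginal dynamics of interacting diffusions on unimodular Galton--Watson trees}, Probab. Theory Related Fields 187 (2023), 817--884.

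\bibitem{LZ} D. Lacker and J. Zhang, \emph{Stationary solutions and local equations for interacting diffusions on regular trees}, arXiv:2111.05416.

\bibitem{LP} J. L. Lebowitz and E. Presutti, \emph{Statistical mechanics of systems of unbounded spins}, Comm. Math. Phys. 50 (1976), 195--218.

\bibitem{Lig} T. M. Liggett, \emph{Interacting particle systems}, Springer, 1985.

\bibitem{LyP} R. Lyons and Y. Peres, \emph{Probability on trees and networks}, Cambridge Univ. Press, 2016.

\bibitem{MS} C. Maes and S. Shlosman, \emph{Rotating states in driven clock- and XY-models}, J. Stat. Phys. 144 (2011), 1238--1246.

\bibitem{Mar} F. Martinelli, \emph{Lectures on Glauber dynamics for discrete spin models}, Lecture Notes in Math. 1717, Springer, 1999, 93--191.

\bibitem{Sch} R. H. Schonmann, \emph{Second order large deviation estimates for ferromagnetic systems in the phase coexistence region}, Comm. Math. Phys. 112 (1987), 409--422.

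\end{thebibliography}

\end{document}
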